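\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathpazo,fullpage}
\usepackage[colorlinks]{hyperref}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{\bfseries Non-Consecutive Alexandrov--Fenchel Inequalities\\ for $k$-Convex Hypersurfaces in High Dimension}
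\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove sharp inequalities between the curvature integrals of a closed $k$-convex hypersurface $\Sigma$ immersed in $\R^{n+1}$, with no assumption on its topology or its global shape. If $n$ exceeds a fixed power of $k$, then
\[
\bigg[\frac1{|S^n|}\int_\Sigma H_k\,da\bigg]^{\frac1{n-k}}\geq\ \bigg[\frac1{|S^n|}\int_\Sigma H_j\,da\bigg]^{\frac1{n-j}}\qquad\text{for every }0\leq j\leq k-2\,,
\]
with equality only for round spheres. For the remaining index $j=k-1$ we obtain a sharp interpolation inequality, and the full inequality under a weak pointwise condition.
\end{abstract}

\noindent\textsc{MSC (2020): 52A40, 53C42, 49Q22.}

\noindent\underline{Keywords}: quermassintegrals, $k$-convexity, optimal transport, sphere theorems.

\section{Introduction and statement of the main result}

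Let $\Sigma$ be a closed hypersurface of $\R^{n+1}$, with area measure $da$ and principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$. Let $\sigma_i$ be the elementary symmetric functions, and set
\[
H_i=\binom ni^{-1}\sigma_i(\kappa)\,,\qquad M_i=\frac1{|S^n|}\int_\Sigma H_i\,da\,,\qquad R_i=M_i^{\frac1{n-i}}\,.
\]
On a round sphere each $R_i$ equals the radius. This paper concerns the inequalities
\begin{equation}\label{eq:AF}
R_k\geq R_j\,,\qquad 0\leq j<k<n\,,
\end{equation}
which Alexandrov and Fenchel established for convex hypersurfaces. It is a long-standing problem whether they hold in the following larger class.

\begin{defi}\label{def:main}
A \emph{$k$-convex hypersurface} consists of
\begin{itemize}
\item a smooth immersion $x\colon\Sigma\to\R^{n+1}$ of a closed $n$-manifold, possibly disconnected;
\item a unit normal field $\nu$ such that the eigenvalues of $A=d\nu$ satisfy $\sigma_1,\dots,\sigma_k\geq0$.
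\end{itemize}
\end{defi}

\noindent The problem goes back to Trudinger~\cite{Tru}, whose argument is incomplete. Guan and Li~\cite{GL} proved~\eqref{eq:AF} for star-shaped $k$-convex hypersurfaces; see~\cite{Li} for a generalization and~\cite{SW} for an axially symmetric class. Assuming $(k+1)$-convexity, Chang and Wang~\cite{CW1} obtained~\eqref{eq:AF} with a non-sharp constant, and sharp bounds for the enclosed volume were found in~\cite{CW2,Qiu}.

The case $k=1$ is Minkowski's inequality. The potential-theoretic method behind the sphere theorems of~\cite{AM,BMM} was developed in~\cite{AFM} into a proof of this inequality for outward minimizing domains, a result first obtained by Huisken; see also~\cite{FS}. In $\R^3$ the minimizing assumption has recently been removed~\cite{FM,LL2,LW}. For $n\geq3$, the only sharp case of~\eqref{eq:AF} we know of that needs no form of star-shapedness, symmetry or minimality is due to Li and Li~\cite{LL1}. It treats $(k,j)=(n-1,n-2)$ for embedded topological spheres.

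Our main result settles all non-consecutive pairs of indices when the dimension is large.

\begin{theo}\label{theo:main}
There is an absolute constant $a_0$ with the following property. Let $k\geq2$ and $n\geq k^{a_0}$, and let $\Sigma$ be a $k$-convex hypersurface in the sense of Definition~\ref{def:main}. Then
\[
R_k\geq R_j\qquad\text{for every }0\leq j\leq k-2\,.
\]
Equality holds for some such $j$ if and only if $\Sigma$ is a round sphere.
\end{theo}

\begin{rem}
Our proof does not cover low dimensions, and we have not computed $a_0$. Nor does it settle the case $j=k-1$ in general. In particular, it gives no information on Minkowski's inequality for mean convex domains of $\R^{n+1}$, $n\geq3$, which is listed as open in~\cite{FM}.
\end{rem}

\subsection{Consecutive indices - An interpolation inequality}

Theorem~\ref{theo:main} is the case $\lambda=1$ of part (i) below. The missing inequality $R_k\geq R_{k-1}$ would be the case $\lambda=0$.

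\begin{theo}\label{theo:ext}
Let $k$, $n$ and $\Sigma$ be as in Theorem~\ref{theo:main}.
\begin{itemize}
\item[(i)] If $0\leq j\leq k-2$ and $2n^{-1/100}\leq\lambda\leq1$, then $R_k\geq R_{k-1}^{1-\lambda}R_j^{\lambda}$.
\item[(ii)] Write $(\kappa|p)$ for the vector $\kappa$ with its $p$-th entry deleted. If
\begin{equation}\label{eq:pinch}
\sigma_k(\kappa|p)\geq-n^{1/100}\sigma_k(\kappa)\qquad\text{on $\Sigma$, for all $p$,}
\end{equation}
then $R_k\geq R_{k-1}$.
\end{itemize}
In both cases equality holds if and only if $\Sigma$ is a round sphere.
\end{theo}

\noindent For comparison, $(k+1)$-convexity implies the much stronger condition $\sigma_k(\kappa|p)\geq0$.

\subsection{Geometric consequences - A sphere theorem}

In~\cite{BMM}, balls are characterized by a bound on the mean curvature in terms of the capacity. Theorem~\ref{theo:main} gives an analogous statement for curvature quotients, in which the bound is only required on average.

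\begin{cor}[Sphere Theorem]
Let $k$, $n$ and $\Sigma$ be as in Theorem~\ref{theo:main}, and suppose that
\[
\int_\Sigma\big(H_k-R_j^{\,j-k}H_j\big)\,da\leq0
\]
for some $j\leq k-2$. Then $\Sigma$ is a round sphere.
\end{cor}
\begin{proof}
The hypothesis says that $R_k^{n-k}\leq R_j^{n-k}$, so equality holds in Theorem~\ref{theo:main}.
\end{proof}

\section{Geometric ideas and strategy of the proof}

\subsection{Rough test fields vs smooth test fields}

Transport proofs of curvature inequalities, such as~\cite{Cas,CW1,CW2,BE}, start from $\int H_k\geq\int H_k\scal X\nu$ for a vector field with $|X|\leq1$, and integrate by parts. The resulting errors are measured by the tilt $\eps=1-\scal X\nu$.

We shall see that the chain of integrations by parts from $M_k$ down to $M_j$ produces the nonnegative terms $\int\eps H_i$, $j<i\leq k$. When $j\leq k-2$ these include $\int\eps H_{k-1}$, and $k$-convexity is enough for this term to dominate $\int\eps H_i$ for all $i<k$. The latter step uses the positivity of the Newton tensors in the same way as~\cite{CW1}.

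To absorb the errors we need $|DX|\ll n$, and optimal transport maps satisfy no such bound. We therefore average a transport map over small translations, in a way that leaves the normal field of the sphere unchanged. This proves the result up to an exponentially small additive error. If that error matters, then $\Sigma$ is exponentially close to a sphere in measure, and we conclude with a second, explicit test field.

\subsection{Conventions and outline of the proof}

From now on, integrals over $\Sigma$ with no measure displayed refer to $dm=da/|S^n|$, and $d\omega$ is the uniform probability measure on $S^n$. For matrices, $|E|$ is the Hilbert--Schmidt norm, $E:E'$ is the scalar product and $\mathring E$ is the traceless part. We put
\[
\Theta=H_0+\dots+H_{k-1}\,,\qquad \vartheta_0=n^{-\frac1{100}},\quad\delta=n^{-\frac1{30}},\quad\eta=n^{-\frac1{20}},\quad\ell=n^{-\frac34},\quad N=n^{\frac25}.
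\]
The letter $c$ denotes positive absolute constants. The letter $C$ denotes positive quantities bounded by an absolute power of $k$. Finitely many of these occur, and we take $a_0$ so large that they are all at most $n^{1/1000}$ and that $n$ exceeds any absolute constant needed. A quantity is \emph{negligible} if it is bounded by $e^{-cN}$. We write $\N$ for such quantities, and note that $n^C\N=\N$.

Fix $j\leq k-2$. We call $\vartheta$ \emph{admissible} if $\vartheta\in[\vartheta_0,1]$, or if $\vartheta=0$ and~\eqref{eq:pinch} holds. Set
\[
\mathcal K=H_k-(1-\vartheta)H_{k-1}-\vartheta H_j\,,\qquad \D=\int_\Sigma\mathcal K\,.
\]
After a dilation we may assume that
\begin{equation}\label{eq:norm}
M_0\leq1\,,\quad M_1,\dots,M_{k-1}\leq n\,,\qquad\text{with equality in at least one of these.}
\end{equation}

\begin{theo}\label{theo:norm}
Let $k$, $n$ and $\Sigma$ be as in Theorem~\ref{theo:main}, assume~\eqref{eq:norm}, and let $\vartheta$ be admissible. If $M_0<1$, then $\D\geq1$. If $M_0=1$, then $\D\geq0$, with equality only for a unit sphere.
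\end{theo}

\noindent{\bf Theorem~\ref{theo:norm} implies Theorem~\ref{theo:ext}.}
The choice $\vartheta=1$, $j=0$ shows that $R_k\geq1$. For general admissible $\vartheta$, let $s=(1-\vartheta)(n-k+1)+\vartheta(n-j)\geq n-k$. Then
\[
R_k^s\geq M_k\geq(1-\vartheta)M_{k-1}+\vartheta M_j\geq M_{k-1}^{1-\vartheta}M_j^\vartheta=\big(R_{k-1}^{1-\lambda}R_j^\lambda\big)^s,\qquad\lambda=\frac{\vartheta(n-j)}s\,.
\]
Here $\lambda$ is continuous in $\vartheta$, satisfies $\lambda\leq2\vartheta$, and equals $1$ at $\vartheta=1$. This gives both inequalities, and equality forces $\D=0$.

\medskip
Theorem~\ref{theo:norm} is trivial if $M_k\geq n+1$, so \emph{we assume throughout that $M_k\leq n+1$}. Section~\ref{sec:id} contains the integration by parts. In Section~\ref{sec:field} we construct the first test field and reduce to the case $M_0=1$ with negligible tilt. In Section~\ref{sec:conc} we locate a nearby sphere, and in Section~\ref{sec:near} we conclude. The auxiliary facts are collected in Appendix~\ref{app}.

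\section{Integral identities via Newton tensors}\label{sec:id}

Let $\mathcal M$ be the mixed discriminant of $n$ endomorphisms of $T\Sigma$, normalized by $\mathcal M(I,\dots,I)=1$. Writing $A[i]$ for $i$ copies of $A$, define
\[
\tfrac1nS_i:E=\mathcal M\big(A[i],E,I[n-i-1]\big)\,,\qquad\mathcal B_i(E,E')=\mathcal M\big(A[i],E,E',I[n-i-2]\big)\,.
\]
The normalized Newton tensor $S_i$ has eigenvalues $\sigma_i(\kappa|p)/\binom{n-1}i$. It is divergence free, with $\tr S_i=nH_i$ and $S_i:A=nH_{i+1}$. The bounds on $S_i$ and $\mathcal B_i$ that we use are in Lemma~\ref{lem:alg}.

Let $X$ be a smooth $\R^{n+1}$-valued map on an open part of $\Sigma$, with $|X|\leq1$. Split $dX-dx$ into its tangential and normal parts, and set
\[
dX-dx=E+\nu\otimes b\,,\qquad\eps=1-\scal X\nu\,,\qquad\beta=\tfrac1n\tr E\,,\qquad q_i=\tfrac1nS_i:E\,.
\]
Then $0\leq\eps\leq2$ and $|X^T|^2\leq|X-\nu|^2\leq2\eps$. By Lemma~\ref{lem:alg},
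\begin{equation}\label{eq:q}
|q_i-\beta H_i|\leq CH_i|\mathring E|/n\qquad(i\leq k-1)\,.
\end{equation}
Since $\nabla X^T=I+E-(1-\eps)A$, we have
\begin{equation}\label{eq:I1}
H_{i+1}-H_i=\eps H_{i+1}+q_i-\tfrac1n\Div(S_iX^T)\,.
\end{equation}

\begin{pro}\label{pro:chain}
Let $\zeta\colon\Sigma\to[0,1]$ be smooth, and let $X$ be as above near its support. Set $\Lambda=|\mathring E|+|b|$ and
\begin{gather*}
G=\int_\Sigma\zeta\eps\Theta\,,\qquad G^+=\int_\Sigma\zeta\eps\,(H_k+\beta_+H_{k-1})\,,\\
\Rem=\int_\Sigma\Theta\bigg[\zeta\Big(\eps\beta_-+\frac{\sqrt\eps\,\Lambda}n+\frac{\Lambda^2}{n^2}\Big)+\frac{|\nabla\zeta|}n(1+|E|)\bigg]\,.
\end{gather*}
For admissible $\vartheta$,
\[
\int_\Sigma\zeta\mathcal K\ \geq\ \big(1+\vartheta(k-1-j)\big)\int_\Sigma\zeta\beta+\frac12G^++\frac{\vartheta_0}CG-C\Rem\,.
\]
\end{pro}

\begin{proof}
Put $g_i=\int\zeta\eps H_i$ and $Q_i=\int\zeta q_i$.

We first compare the $Q_i$. For $1\leq i\leq k-1$, consider the $(n-1)$-form
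\[
\Xi=\tfrac1{n!}\det\big(\nu,\,X,\,d\nu[i-1],\,dX-dx,\,dx[n-i-1]\big)\,.
\]
In $d\Xi$, differentiating $X$ gives $(q_{i-1}+\mathcal B_{i-1}(E,E))\,da$. Differentiating $\nu$ gives
\[
-\tfrac1{n!}\det\big(X,\,d\nu[i],\,dX-dx,\,dx[n-i-1]\big)=\big(-(1-\eps)q_i+\tfrac1nS_i(X^T,b)\big)\,da\,.
\]
Also $d\zeta\wedge\Xi=\mathcal B_{i-1}(X^T\otimes d\zeta,E)\,da$. By Stokes' theorem,
\[
Q_i-Q_{i-1}=\int_\Sigma\Big[\zeta\Big(\eps q_i+\tfrac1nS_i(X^T,b)+\mathcal B_{i-1}(E,E)\Big)+\mathcal B_{i-1}(X^T\otimes d\zeta,E)\Big]\,.
\]
By~\eqref{eq:q} and Lemma~\ref{lem:alg}, the right-hand side is at least $\int\zeta\eps\beta_+H_i-C\Rem$. On the other hand,~\eqref{eq:I1} gives $\int\zeta(H_{i+1}-H_i)\geq g_{i+1}+Q_i-C\Rem$ for $i\leq k-1$. Since $\mathcal K=(H_k-H_{k-1})+\vartheta\sum_{i=j}^{k-2}(H_{i+1}-H_i)$, we obtain
\begin{equation}\label{eq:chain}
\int_\Sigma\zeta\mathcal K\geq\big(1+\vartheta(k-1-j)\big)Q_0+G^++\vartheta g_{k-1}-C\Rem\,.
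\end{equation}

Next we compare the $g_i$. Multiply~\eqref{eq:I1}, with index $i-1$, by $\zeta\eps$ and integrate. Using $\nabla\eps=-b-AX^T$, we find for $1\leq i\leq k$
\[
g_{i-1}\leq g_i+\frac1n\int_\Sigma\zeta\,S_{i-1}(X^T,AX^T)+C\Rem\,.
\]
The eigenvalues of $S_{i-1}A$ are $(\sigma_i-\sigma_i(\kappa|p))/\binom{n-1}{i-1}$. For $i\leq k-1$ they are at most $\frac niH_i$, so $g_{i-1}\leq(1+\frac2i)g_i+C\Rem$. As $\prod_{1\leq i<k}(1+\frac2i)\leq k^2$, it follows that $G\leq Cg_{k-1}+C\Rem$. Together with~\eqref{eq:chain}, this proves the claim for $\vartheta\geq\vartheta_0$.

Under~\eqref{eq:pinch}, the same argument with $i=k$ gives $g_{k-1}\leq C\vartheta_0^{-1}g_k+C\Rem$. In this case we use half of the term $G^+\geq g_k$ instead of $\vartheta g_{k-1}$.
\end{proof}

\section{A smooth test field via optimal transport}\label{sec:field}

Throughout this section $\zeta\equiv1$.

\medskip
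\noindent{\bf The kernel.}
Fix a smooth nonincreasing log-concave function $\chi$ on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and positive exactly on $[0,1)$. Let $\gamma$ be the probability density on $\R^{n+1}$ proportional to $\chi(|v|/\eta)e^{-|v|^2/2\ell^2}$. We write $\E$ for expectation with respect to $\gamma(v)\,dv$, and put $z=-\nabla\log\gamma$. Then $\E z=0$, and $\E\scal ze^2\leq2\ell^{-2}$ for unit vectors $e$. By Gaussian concentration, for any fixed matrix $B$ we have
\begin{equation}\label{eq:typ}
z=v/\ell^2\,,\qquad|v|^2\leq(1+\eta/10)\,n\ell^2\,,\qquad|Bv|\leq2\sqrt N\ell\,|B|
\end{equation}
outside an event on which $1+|z|^2$ has negligible integral. Note that $\sqrt N/\ell=\eta n$.

\medskip
\noindent{\bf The rays.}
Let $\tilde H_i$ and $\tilde S_i$ be the analogues of $H_i$ and $S_i$ for the Codazzi tensor $A+n^{-2}I$. Then $H_i\leq\tilde H_i\leq H_i+Cn^{-2}\Theta$ for $i\leq k$. Define
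\[
p_i(y)=\int_\Sigma\gamma(y-x)\tilde H_i\,da\,,\quad p=\sum_{i<k}p_i\,,\quad U=\{p\leq e^{-\eta n}\}\,,\quad\alpha(x)=\E\,1_U(x+v)\,.
\]
Apply Lemma~\ref{lem:rays} to the density $p_0+e^{-N}p$. We obtain a unit vector field $\xi$ that equals $\omega$ on a ray $\{y_\omega+s\omega:s>0\}$, together with the decomposition $dy=|S^n|J_\omega(s)\,ds\,d\omega$ on $\{p_0>0\}$. On almost every ray,
\begin{equation}\label{eq:mass}
\int_0^\infty(p_0+e^{-N}p)\,J\,ds=M_0+e^{-N}\sum_{i<k}\int_\Sigma\tilde H_i\leq1+\N\,,\qquad\frac{J'}J\geq nJ^{-1/n}.
\end{equation}

\medskip
\noindent{\bf The field.}
For $\omega\in S^n$ and $|v|<1$, let $r=r(\omega,v)>0$ be such that $w=r\omega-v$ is a unit vector. Thus $w$ is the normal of the unit sphere centered at $v$, at the point where it meets the half-line $\R_+\omega$. With $t_0=\scal w\omega$, we have
\[
t_0=\sqrt{1-|v|^2+\scal v\omega^2}\,,\qquad r=\scal v\omega+t_0\,,\qquad\nabla_vr=w/t_0\,.
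\]
On the support of $\gamma$, both $r$ and $t_0$ lie in $[1-\eta,1+\eta]$. Our test field is
\[
X(x)=\E\,w\big(\xi(x+v),v\big)=\int w\big(\xi(y),y-x\big)\,\gamma(y-x)\,dy\,.
\]
It is smooth on $\R^{n+1}$, with $|X|\leq1$ and $2\eps=\E|w-\nu|^2$.

To almost every pair $(x,v)$ there correspond $\omega$ and $s$ with $x+v=y_\omega+s\omega$. We set
\[
\rho=J_\omega(s)/r^n\,,\qquad\tau=\scal\omega\nu/t_0\,,\qquad K=4\eta n\,.
\]
Then $|\tau-1|\leq2|w-\nu|$ and
\begin{equation}\label{eq:rho}
rJ'/J\geq n\rho^{-1/n}\geq(n-\log\rho)_+\,,\qquad\log\rho\leq K\quad\text{if }x+v\notin U\,.
\end{equation}
To check the last bound, let $y=x+v\notin U$. The points of $\Sigma$ at distance more than $\eta/4$ from $y$ contribute at most $e^{-n}$ to $p(y)$, because $\eta^2/\ell^2=n^{7/5}$. Hence $p(y+s'\omega)\geq p(y)/4$ for $0\leq s'\leq\ell^2$. As $J$ is increasing,~\eqref{eq:mass} yields $J(s)\leq8\ell^{-2}e^{N+\eta n}\leq e^{2\eta n}$. Finally $r^{-n}\leq e^{2\eta n}$.

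\begin{lem}\label{lem:field}
On $\Sigma$ we have $|dX-dx|\leq C\sqrt\eps/\ell$ and
\begin{equation}\label{eq:beta}
n\beta\geq\E\Big[\frac{rJ'}J-n+\tau-1\Big]+|S^n|\int J_\omega(0)\,(r\gamma)(y_\omega-x)\,d\omega-C\eta n\eps-\N\,.
\end{equation}
In particular $-C\eta-\alpha\leq\beta$ and $|\beta|\leq Cn^{1/4}\sqrt\eps$.
\end{lem}

\begin{proof}
Differentiation under the integral sign gives
\[
D_eX-e=-\E\big[\scal we\,\omega/t_0\big]+\E\big[\scal ze(w-\nu)\big]\,.
\]
For tangent $e$ we have $\scal we=\scal{w-\nu}e$. Moreover $|\E[gz]|^2\leq2\ell^{-2}\E g^2$ for each component $g$ of $w-\nu$. This proves the first bound, and with it the bound on $|\beta|$.

Taking $e=\nu$ and using~\eqref{eq:typ},
\[
\scal{D_\nu X}\nu=\E\big[1-\tau\scal w\nu\big]-\tfrac12\E\big[|w-\nu|^2\scal z\nu\big]\leq\E[1-\tau]+C\eta n\eps+\N\,.
\]
Since $\E v=0$, the divergence of $X$ in $\R^{n+1}$ equals $-|S^n|\iint\frac d{ds}(r\gamma)\,J\,ds\,d\omega$. We integrate by parts in $s$ and subtract $\scal{D_\nu X}\nu$. The result is $n(1+\beta)$, and~\eqref{eq:beta} follows. The lower bound on $\beta$ then comes from~\eqref{eq:rho}.
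\end{proof}

\noindent{\bf The region of low density.}
The next lemma shows that the set $U$, where $X$ may fail to expand, causes no loss.

\begin{lem}\label{lem:low}
We have $\int_\Sigma\alpha\Theta\leq C\delta G^++\N$.
\end{lem}

\begin{proof}
Let $i\leq k-1$ and $y\in U$. Apply Lemma~\ref{lem:sob} to $f=|S^n|\gamma(y-\cdot)$, and note that $\int f\tilde H_i=p_i(y)$. Let $p_i'(y)$ be the part of this integral coming from the points $x$ at which $v=y-x$ satisfies~\eqref{eq:typ}, with $B$ the traceless part of $\tilde S_i(x)$ composed with the projection on $T_x\Sigma$.

At these points, Stirling's formula $|S^n|\geq n^{-1}(2\pi e/n)^{n/2}$ and Lemma~\ref{lem:alg} give
\[
f^{1/n}\geq n^{1/4}e^{-\eta/10}\,,\qquad\tfrac1n|\tilde S_i\nabla f|\leq n^{1/4}(1+\eta/4)\,f\tilde H_i\,.
\]
Since $p_i'(y)\leq e^{-\eta n}$, the right-hand side of~\eqref{eq:sob} is at least $n^{1/4}(1+\eta/2)p_i'(y)$. We integrate over $U$ with respect to $dy/|S^n|$. The pairs violating~\eqref{eq:typ} contribute negligibly, so
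\[
\tfrac14\eta n^{1/4}\int_\Sigma\alpha\tilde H_i\leq\int_\Sigma\alpha\tilde H_{i+1}+\N\,.
\]
Summing over $i$ and absorbing, we get $\int\alpha\Theta\leq Cn^{-1/5}\int\alpha H_k+\N$.

Now multiply~\eqref{eq:I1}, with $i=k-1$, by $\alpha$ and integrate. We have $|\nabla\alpha|\leq2\eta n\alpha+\N$ by~\eqref{eq:typ}, hence
\[
\int_\Sigma\alpha H_k\leq\int_\Sigma\eps H_k+\int_\Sigma\alpha H_{k-1}(C+\beta_+)+\N\,.
\]
Distinguishing the cases $\eps\leq n^{-1/6}$ and $\eps>n^{-1/6}$, Lemma~\ref{lem:field} gives $\beta_+\leq Cn^{1/6}(1+\eps\beta_+)$. Therefore $\int\alpha\Theta\leq C\delta(G^++\int\alpha\Theta)+\N$, which proves the claim.
\end{proof}

\noindent{\bf The mean divergence.}
The following is the main estimate. Its error is a small multiple of the tilt, although the averaging length $\ell$ is much larger than $1/n$.

\begin{lem}\label{lem:ent}
If $M_0=1$, then $\int_\Sigma\beta\geq-C\eta\int_\Sigma\eps-2\int_\Sigma\alpha-\N$.
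\end{lem}

\begin{proof}
\emph{Step 1: reduction to an entropy on each ray.}
Fix $\omega$. On $\Sigma\times[0,\infty)$ consider the map $v=y_\omega+s\omega-x$ and the measures
\[
\PP=\gamma(v)J(s)\,da\,ds\,,\qquad\PP^0=\gamma(v)J(0)\,da\otimes\delta_{s=0}\,.
\]
Then $\int_\Sigma\E[\,\cdot\,]=\iint\,\cdot\ d\PP\,d\omega$. The mass $\bar\mu$ of $\PP$ is at most $1+\N$ by~\eqref{eq:mass}, and its mean is $1$. Hence $\int|\bar\mu-1|\,d\omega\leq\N$.

The map $v$ has Jacobian $|\scal\omega\nu|$. For almost every $\omega$, this is nonzero almost everywhere. If $\Sigma$ were the unit sphere, $v_\#\PP$ would be the probability measure
\[
\Pi=r^nt_0^{-1}\gamma\,dv\,.
\]
In general $v_\#\PP=\mu\Pi$ and $v_\#(\tau\PP)=F\Pi$, where, summing over preimages,
\[
\mu=\sum\rho/|\tau|\,,\qquad F=\sum\rho\sgn\tau\,.
\]
Define $e$ by $v_\#(|w-\nu|^2\PP)=\mu e\,\Pi$, so that $|F-\mu|\leq2\mu\sqrt e$. Put $\psi=\min(\log\mu,K+1)$ and
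\[
d=\frac{rJ'}J-n+\tau-1+\psi+2\tau_-+n1_U(x+v)\,.
\]
We claim that $d\geq0$. If $\psi=\log\mu$, this follows from~\eqref{eq:rho} and $\log\mu\geq\log\rho+1-|\tau|$. If $\psi=K+1$, it follows from~\eqref{eq:rho} alone.

Set $D_\omega=\int d\;d\PP+\int r\,d\PP^0$ and $\alpha_\omega=\PP(x+v\in U)$. Since $\tau_-\leq4|w-\nu|^2$, inequality~\eqref{eq:beta} gives
\begin{equation}\label{eq:step1}
n\int_\Sigma\beta\geq\int\Big(D_\omega-\int\mu\psi\,d\Pi\Big)d\omega-C\eta n\int_\Sigma\eps-n\int_\Sigma\alpha-\N\,.
\end{equation}

\emph{Step 2: the gradient of $F$.}
Let $\varphi$ be a test vector field in the variable $v$. The field $\omega\Div\varphi-\partial_\omega\varphi$ is divergence free, so it has zero flux through any closed hypersurface. Hence
\[
\int r^nF\Div\varphi\,dv=\iint J\scal\omega\nu\Div\varphi\,da\,ds=\iint J\,\frac d{ds}\scal\varphi\nu\,da\,ds\,.
\]
Integrating by parts in $s$ and using $\nabla_vr=w/t_0$, we see that $F$ has bounded variation, with
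\[
r^nt_0^{-1}\gamma\,DF=v_\#\Big[\frac1{rt_0}\Big(\frac{rJ'}J\,\nu-n\tau w\Big)\PP+\frac\nu{t_0}\PP^0\Big]\,.
\]
By the definition of $d$, we have $|rJ'/J-n|\leq d+|\psi|+C|w-\nu|+n1_U$. So the variation of $F$ weighted by the density of $\Pi$ satisfies
\begin{equation}\label{eq:DF}
|DF|_\Pi\leq C\big(n\mu\sqrt e+\mu|\psi|\big)\Pi+\mathfrak m\,,
\end{equation}
where $\mathfrak m$ is a measure of mass $|\mathfrak m|\leq C(D_\omega+n\alpha_\omega)$.

\emph{Step 3: Gaussian isoperimetry.}
Let $\bar F$ be a median of $F$ and let $u=F-\bar F$. Both $|\bar F|$ and $\int|u|\,d\Pi$ are at most $C$. Define
\[
\Psi(t)=\int_0^{|t|}\min\big(\log(1+s),K\big)\,ds\,,\qquad\varpi(t)=\frac{\Psi'(|t|)}{\sqrt{\log(2+|t|)}}\,.
\]
The function $\Psi$ is convex, with $\Psi(2t)\leq4\Psi(t)$. We also have the elementary bounds
\begin{gather*}
\varpi\leq\sqrt K\,,\qquad(1+|t|)\,\varpi(t)^2\leq C\Psi(t)\,,\\
\mu\psi-\mu+1\leq C\Psi(\mu-1)\,,\qquad\mu\psi^2\leq CK\Psi(\mu-1)\,.
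\end{gather*}
Where $e\leq1/16$ we have $\mu\leq2F\leq C(1+|u|)$, and elsewhere $\mu\leq16\mu e$. Consequently
\begin{equation}\label{eq:dich}
\varpi(u)^2\mu\leq C\Psi(u)+CK\mu e\,,\qquad\Psi(\mu-F)\leq\Psi(2\mu\sqrt e)\leq C\Psi(u)+CK\mu e\,.
\end{equation}

Since $r$ is concave in $v$, inequality~\eqref{eq:iso} applies to $\Pi$ with $\varkappa=1/(2\ell^2)$. For $t>0$, the sets $\{\pm u>t\}$ have measure at most $\min(1/2,C/t)$. The coarea formula and~\eqref{eq:DF} therefore give
\[
\int\Psi(u)\,d\Pi\leq C\ell\int_\R\varpi(t)\Per_\Pi\{u>t\}\,dt\leq C\ell\int\varpi(u)\big(n\mu\sqrt e+\mu|\psi|\big)d\Pi+C\ell\sqrt K\,|\mathfrak m|\,.
\]
By Young's inequality,~\eqref{eq:dich} and $n^2\ell^2\leq K$,
\[
\int\Psi(u)\,d\Pi\leq CK\int\mu e\,d\Pi+C\ell^2K\int\Psi(\mu-1)\,d\Pi+C\ell\sqrt K\,|\mathfrak m|\,.
\]
By~\eqref{eq:dich} the same bound holds for $\int\Psi(\mu-\bar F)\,d\Pi$. By Jensen's inequality it then holds for $\Psi(\bar\mu-\bar F)$, and so for $\int\Psi(\mu-\bar\mu)\,d\Pi$. As $\ell^2K\leq n^{-1/2}$, we can absorb the middle term and obtain
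\[
\int\mu\psi\,d\Pi\leq CK\int\mu e\,d\Pi+Cn^{-1/4}(D_\omega+n\alpha_\omega)+C|\bar\mu-1|\,.
\]
We insert this in~\eqref{eq:step1}. Since $\iint\mu e\,d\Pi\,d\omega=2\int_\Sigma\eps$ and $\int\alpha_\omega\,d\omega=\int_\Sigma\alpha$, the lemma follows.
\end{proof}

\noindent{\bf The inequality up to a negligible error.}
By Lemma~\ref{lem:field}, $\eps H_{i+1}+|q_i|\leq Cn^{1/4}\sqrt\eps\,\Theta$ for $i\leq k-2$. Thus~\eqref{eq:I1}, the Cauchy--Schwarz inequality and~\eqref{eq:norm} give, for Lipschitz $f$ on $\Sigma$,
\begin{equation}\label{eq:equi}
\Big|\int_\Sigma f\,(H_i-1)\Big|\leq Cn^{3/4}\sqrt G\,\big(\|f\|_\infty+\|\nabla f\|_\infty\big)\qquad(i\leq k-1)\,.
\end{equation}

\begin{pro}\label{pro:red}
If $M_0<1$, then $\D\geq1$. If $M_0=1$ and $\D\leq0$, then $G$ is negligible.
\end{pro}

\begin{proof}
Lemmas~\ref{lem:field} and~\ref{lem:low} give $\Rem\leq C\eta G+C\delta G^++\N$. If $M_0=1$, Proposition~\ref{pro:chain} and Lemma~\ref{lem:ent} then yield $\D\geq\vartheta_0G/C-\N$.

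If $M_0<1$, we use $\beta\geq-C\eta-\alpha$ in place of Lemma~\ref{lem:ent} and get $\D\geq\vartheta_0G/C-1$. In this case $M_i=n$ for some $i\leq k-1$, by~\eqref{eq:norm}. So~\eqref{eq:equi} with $f=1$ gives $G\geq\sqrt n/C$, and $\D\geq1$.
\end{proof}

\section{Concentration via degree}\label{sec:conc}

\emph{From now on we assume that $M_0=1$ and $\D\leq0$.} To prove Theorem~\ref{theo:norm} we must show that $\Sigma$ is a unit sphere.

\begin{pro}\label{pro:conc}
After a translation of $\Sigma$,
\begin{equation}\label{eq:conc}
\int_\Sigma\Theta\min(1,|x-\nu|)\leq\N\,,\qquad\Big|\int_\Sigma f(x)H_i-\int f\,d\omega\Big|\leq\N\|f\|_{C^1}
\end{equation}
for all $f\in C^1(\R^{n+1})$ and all $i\leq k-1$.
\end{pro}

\begin{proof}
Let $X$ be the field of Section~\ref{sec:field}. The map $Y=(x-X,|X|^2)\colon\Sigma\to\R^{n+2}$ satisfies $|dY|\leq C\sqrt\eps/\ell$, so $\int|dY|\leq\N$. By the coarea formula, some cubic grid of negligible mesh has the following property: the preimages $\Sigma_Q$ of its cubes have negligible total perimeter.

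Apply Lemma~\ref{lem:sob} with $i=0$ to the characteristic function of each $\Sigma_Q$, and sum. Since $M_1\leq1+\N$ by~\eqref{eq:equi},
\[
1+2n^{-2}\geq n^{-C/n}\sum_Qm(\Sigma_Q)^{1-1/n}\geq n^{-C/n}\big(\max_Qm(\Sigma_Q)\big)^{-1/n}.
\]
So one of these sets, which we call $\Sigma_0$, has $m(\Sigma_0)\geq n^{-C}$. It contains a point where $\eps$ is negligible. After a translation, both $|x-X|$ and $1-|X|$ are therefore negligible on all of $\Sigma_0$, and $\int_{\Sigma_0}|x-\nu|\leq\N$.

Write $\hat x=x/|x|$. For a function $g$ of bounded variation on $\Sigma$, supported away from $\{x=0\}$, let
\[
F_g(\omega)=\sum_{\hat x=\omega}g\,\sgn\scal{\hat x}\nu\,.
\]
Applying Stokes' theorem to pull-backs of $(n-1)$-forms under $\hat x$ gives
\begin{equation}\label{eq:deg}
|DF_g|\leq\hat x_\#\big(|x|^{1-n}|Dg|\big)\,,
\end{equation}
where the variations refer to $d\omega$ and $dm$.

For $g=1_{\Sigma_0}$, the function $F_g$ is integer valued and has negligible variation. Its mean is $\int_{\Sigma_0}|x|^{-n}\scal{\hat x}\nu=m(\Sigma_0)+\N$. By the $L^1$ Poincar\'e inequality on $S^n$, this mean is negligibly close to an integer. Since $n^{-C}\leq m(\Sigma_0)\leq1$, that integer is $1$. Hence $m(\Sigma\setminus\Sigma_0)$ and $\int|F_g-1|\,d\omega$ are negligible.

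This proves~\eqref{eq:conc} with $1$ in place of $\Theta$ and $H_i$. The weights are restored by~\eqref{eq:equi}. For the first estimate we use $|x-\nu|\leq|x-X|+\sqrt{2\eps}$ and the fact that $x-X$ is $C/\ell$-Lipschitz on $\Sigma$.
\end{proof}

\section{The nearly spherical case and the rigidity statement}\label{sec:near}

We now argue in the spirit of Fuglede~\cite{Fug}. However, $\Sigma$ need not be a radial graph, and part of it may lie far from $S^n$.

\medskip
\noindent{\bf Splitting the hypersurface.}
Put $u=\log|x|$, $\theta=|\nu-\hat x|$ and $\varrho=n^{-2/3}$. Let $\zeta=\cos^2\chi_1(u/\varrho)$, where $\chi_1\colon\R\to[0,\pi/2]$ is a fixed smooth function, equal to $0$ on $[-1,1]$ and to $\pi/2$ outside $(-2,2)$. By~\eqref{eq:conc}, for $|y|\leq\varrho/2$,
\[
\int_\Sigma\zeta(x-y)\frac{x-y}{|x-y|}=-\frac n{n+1}\,y+O(|y|^2)+\N\,.
\]
By Brouwer's theorem this vanishes at some negligible $y$. Translating again, which preserves~\eqref{eq:conc}, we may assume that $\int_\Sigma\zeta\hat x=0$. Set
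\[
P=\int_\Sigma\zeta\theta^2\Theta\,,\qquad T=\int_\Sigma(1-\zeta)\Theta\,,\qquad\Z=P+\frac NnT\,.
\]
These quantities are negligible. Since $|\nabla\zeta|\leq C\varrho^{-1}\sqrt{\zeta(1-\zeta)}\,\theta$,
\begin{equation}\label{eq:cut}
\frac1n\int_\Sigma\Theta|\nabla\zeta|\leq\frac C{n\varrho}\sqrt{PT}\leq C\delta\Z\,.
\end{equation}

\begin{lem}\label{lem:tail}
We have $\int_\Sigma(1-\zeta)\mathcal K\geq\frac N{Cn}T-C\delta\Z$.
\end{lem}

\begin{proof}
Let $T_i=\int(1-\zeta)H_i$. For $i\leq k-1$, the integral of $\tilde H_i$ over $\{\zeta<1\}$ is at most $e^{-cN}$, by~\eqref{eq:conc}. Lemma~\ref{lem:sob} with $f=1-\zeta$, H\"older's inequality and~\eqref{eq:cut} thus give
\[
T_{i+1}\geq(1+cN/n)\,T_i-C\delta\Z\,.
\]
It follows that $\int(1-\zeta)\mathcal K\geq cNT_{k-1}/n-C\delta\Z$ and $T\leq kT_{k-1}+C\delta\Z$.
\end{proof}

\noindent{\bf The angular distribution.}
Restrict $\zeta\,dm$ to the set where $\scal{\hat x}\nu\neq0$; the discarded mass is at most $P$. Let $\mu\,d\omega$ be the image of this restriction under $\hat x$, and let $q\,d\omega$ be the image of $\theta^2$ times the restriction. Let $F=F_g$ for $g=\zeta|x|^n$. Then
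\[
\mu=F+q/2\,,\qquad\int q\,d\omega\leq P\,.
\]
By~\eqref{eq:deg},~\eqref{eq:cut} and $\sqrt{\mu q}\leq\sqrt{F_+q}+q$,
\begin{equation}\label{eq:DF2}
|DF|\leq Cn\sqrt{F_+q}\;d\omega+\mathfrak m\,,\qquad|\mathfrak m|\leq Cn\Z\,.
\end{equation}
In particular $\int|F-1|\,d\omega$ and $\int|\mu-1|\,d\omega$ are negligible.

Let $\mathsf P$ be the orthogonal projection on spherical harmonics of degree at most $n^{1/10}$. It maps measures to $C^3(S^n)$ with norm at most $\exp(n^{1/5})$. Define $f$ and $\Phi$ by
\[
nf=\mathsf P\big[\hat x_\#(\zeta\,dm)\big]-\int_\Sigma\zeta\,,\qquad\Phi=\int|\nabla f|^2d\omega\,.
\]
Derivatives of $f$ are always taken on $S^n$, and functions on $S^n$ are extended $0$-homogeneously. The norm $\|f\|_{C^3}$ is negligible. By our choice of origin, $f$ has no components of degree $0$ or $1$. Hence
\begin{equation}\label{eq:spec}
2n\int f^2d\omega\leq\Phi\,,\qquad\int|\nabla^2f|^2d\omega\leq\int(\Delta f)^2d\omega\leq2n^{11/10}\Phi\,.
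\end{equation}
If $g$ is one of $|\nabla f|^2$, $|\nabla^2f|^2$, $(\Delta f)^2$, then~\eqref{eq:conc} and the bound on $\mathsf P$ give
\begin{equation}\label{eq:transf}
\int_\Sigma\zeta gH_i=\int g\,d\omega+\N\Phi\qquad(i\leq k-1)\,.
\end{equation}

\begin{lem}\label{lem:rad}
We have $\int_\Sigma\zeta u\leq\frac13\Phi+C\delta\Z$.
\end{lem}

\begin{proof}
Let $K'=2n\varrho$. On the support of $\zeta$ we have $nu\leq K'$. Also $\mu(\hat x)\geq\zeta e^{nu}$ almost everywhere on $\{\scal{\hat x}\nu\neq0\}$. Using $\zeta\log(1/\zeta)\leq1-\zeta$ and $\int_\Sigma(1-\zeta)\leq\int(1-\mu)\,d\omega$, we obtain
\[
n\int_\Sigma\zeta u\leq\int\big(\mu\min(\log\mu,K')-\mu+1\big)\,d\omega+K'P\,.
\]
The integrand is at most $\frac35\min(|\mu-1|,\frac1{10})^2+CK'(|\mu-1|-\frac1{10})_+$. This function of $\mu$ is $CK'$-Lipschitz, so we may replace $\mu$ by $F$ in it at the cost of $CK'P$. Let $h$ be the truncation of $F-1$ to $[-\frac1{10},\frac1{10}]$, and let
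\[
y=\big(|F-1|-\tfrac1{20}\big)_+\,,\qquad W=\int\min(y,y^2)\,d\omega\,.
\]
Then $\int|F-1-h|\,d\omega\leq CW$ and
\begin{equation}\label{eq:rad}
n\int_\Sigma\zeta u\leq\frac35\int h^2d\omega+CK'(W+P)\,.
\end{equation}

\emph{Large values.} The set $\{y>0\}$ has negligible measure. So~\eqref{eq:iso} on $S^n$, the coarea formula and~\eqref{eq:DF2} give
\[
W\leq\frac C{\sqrt{nN}}\Big(n\int\min(y,1)\sqrt{F_+q}\,d\omega+n\Z\Big)\leq C\sqrt{\frac nN}\,\big(\sqrt{WP}+\Z\big)\,.
\]
Thus $W\leq Cn\Z/N$, and $K'(W+P)\leq C\delta n\Z$.

\emph{Low frequencies.} The measure $(1+h)\,d\omega$ differs from $\hat x_\#(\zeta\,dm)$ by at most $Cn\Z$ in total variation, and $\int_\Sigma(1-\zeta)\leq n\Z$. As $\Z$ is negligible, we get $|\mathsf Ph-nf|\leq\sqrt\Z$ everywhere. By~\eqref{eq:spec},
\[
\frac35\int(\mathsf Ph)^2d\omega\leq\frac23n^2\int f^2d\omega+C\Z\leq\frac n3\Phi+C\Z\,.
\]

\emph{High frequencies.} Let $h'=h-\mathsf Ph$, so that $|h'|\leq1$, and let $s=n^{-11/10}$. The operator $\nabla e^{t\Delta}$ has norm at most $t^{-1/2}$ on both $L^2(S^n)$ and $L^\infty(S^n)$. By~\eqref{eq:DF2}, $|Dh|\leq Cn\sqrt q\,d\omega+\mathfrak m$. Therefore
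\[
\frac12\|h'\|_2^2\leq\int h\,(h'-e^{s\Delta}h')\,d\omega=\int_0^s\!\!\int\scal{\nabla e^{t\Delta}h'}{Dh}\,dt\leq C\sqrt s\,\big(n\sqrt P\,\|h'\|_2+n\Z\big)\,.
\]
Hence $\|h'\|_2^2\leq Cn^{9/10}\Z\leq C\delta n\Z$. Inserting the three estimates in~\eqref{eq:rad} proves the lemma.
\end{proof}

\noindent{\bf The second test field.}
We apply Proposition~\ref{pro:chain} with the cutoff $\zeta$ and the field
\[
X=\frac{\hat x-\nabla f}{\sqrt{1+|\nabla f|^2}}\,.
\]
The symbols $\eps,\beta,E,\Lambda,G,\Rem$ now refer to this field. On the support of $\zeta$, the differential of $\hat x$ along $\Sigma$ is $e\mapsto e^{-u}(e-\scal e{\hat x-\nu}\hat x)$. Hence
\begin{gather*}
|E|\leq C\,,\qquad|\beta|\leq C\varrho\,,\qquad\Lambda\leq C\big(\theta+|\nabla f|+|\nabla^2f|\big)\,,\\
\eps\leq\theta^2+|\nabla f|^2\,,\qquad\theta^2\leq4\eps+2|\nabla f|^2\,.
\end{gather*}
Together with~\eqref{eq:cut},~\eqref{eq:spec} and~\eqref{eq:transf}, these bounds give
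\begin{equation}\label{eq:errors}
\Rem\leq C\delta(\Z+\Phi)\,,\qquad P\leq4G+C\Phi\,.
\end{equation}

\begin{lem}\label{lem:core}
We have $\int_\Sigma\zeta\beta\geq\frac1{10}\Phi-C\delta\Z$.
\end{lem}

\begin{proof}
Since $\|f\|_{C^2}$ is negligible, the divergence of $X$ in $\R^{n+1}$ is at least
\[
e^{-u}\big(n-\Delta f-\tfrac{n+1}2|\nabla f|^2\big)\,.
\]
As $X$ is a $0$-homogeneous unit field,
\[
\scal{D_\nu X}\nu=\scal{D_{\nu-\hat x}X}{\nu-X}\leq C(\theta^2+|\nabla f|^2)\,.
\]
For $|u|\leq2\varrho$ we have $e^{-u}\geq1-u+u^2/3$ and $|(e^{-u}-1)\Delta f|\leq nu^2/3+C(\Delta f)^2/n$. Thus
\[
n\beta\geq-nu-\Delta f-0.51\,n|\nabla f|^2-C\theta^2-C(\Delta f)^2/n\,.
\]
By the definition of $f$, we have $-\int_\Sigma\zeta\Delta f=n\Phi$. The claim now follows from Lemma~\ref{lem:rad},~\eqref{eq:spec} and~\eqref{eq:transf}, because $1-\frac13-0.51>0.15$.
\end{proof}

\noindent{\bf End of the proof of Theorem~\ref{theo:norm}.}
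By Proposition~\ref{pro:chain}, Lemma~\ref{lem:core} and~\eqref{eq:errors},
\[
\int_\Sigma\zeta\mathcal K\geq\frac\Phi{10}+\frac{\vartheta_0}CG-C\delta(\Z+\Phi)\geq\frac{\vartheta_0}CP-C\delta\Z\,.
\]
Adding Lemma~\ref{lem:tail}, we arrive at
\[
0\geq\D\geq\Big(\frac{\vartheta_0}C-C\delta\Big)\Z\,.
\]
The factor in parentheses is positive, so $\Z=0$. This means that $\zeta\equiv1$ and $\nu\equiv\hat x$.

Each component of $\Sigma$ therefore covers a sphere centered at the origin, and the covering is trivial because $n\geq2$. Each component has measure $m$ at least $e^{-2n\varrho}$. Since $n\varrho\ll N$, estimate~\eqref{eq:conc} shows that its radius is $1+\N$. As $M_0=1$, there is exactly one component, and it is the unit sphere. Together with Proposition~\ref{pro:red}, this proves Theorem~\ref{theo:norm}. \qed

\appendix

\section{Auxiliary facts and algebraic estimates}\label{app}

Most of the statements below are known in some form. We include proofs because we need the dependence of the constants on $n$ and $k$.

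\medskip
\noindent{\bf Symmetric functions.}
Let $\Gamma_i=\{\sigma_1,\dots,\sigma_i>0\}$. We use Newton's inequalities, G\aa rding's inequality~\cite{Gar}, and the standard fact that $\kappa\in\Gamma_{i+1}$ implies $(\kappa|p)\in\Gamma_i$. The proof of~\eqref{eq:LT} follows Lin and Trudinger~\cite{LT}.

\begin{lem}\label{lem:alg}
Let $\sigma_1,\dots,\sigma_k\geq0$. For $i\leq k-1$,
\[
S_i\geq0\,,\qquad|S_i-H_iI|\leq CH_i\,,\qquad\det S_i\geq n^{-C}H_{i+1}^{\,i}H_i^{\,n-i-1}\,.
\]
For $i\leq k-2$ and arbitrary matrices $E$ and $E'$,
\[
|\mathcal B_i(E,E')|\leq CH_i|E||E'|/n\,,\qquad\mathcal B_i(E,E)\geq-CH_i|\mathring E|^2/n^2\,.
\]
\end{lem}

\begin{proof}
By continuity we may assume that $\kappa\in\Gamma_k$. Then $S_i>0$. Put $y_p=\kappa_p\sigma_{i-1}(\kappa|p)$, so that $\sigma_i(\kappa|p)=\sigma_i-y_p$. For $i=0$ all the $y_p$ vanish. For $i\geq1$, Newton's inequality gives
\[
\tfrac1i\sigma_{i-1}(\kappa|p)^2\leq\sigma_{i-1}(\kappa|p)^2-\sigma_i(\kappa|p)\sigma_{i-2}(\kappa|p)=\sigma_{i-1}\sigma_{i-1}(\kappa|p)-\sigma_i\sigma_{i-2}(\kappa|p)\,.
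\]
Multiply by $\kappa_p^2$ and sum, using $\sum\kappa_p^2\sigma_{i-1}(\kappa|p)=\sigma_1\sigma_i-(i+1)\sigma_{i+1}$. We find
\begin{equation}\label{eq:y}
\sum_py_p^2\leq i\big(i\sigma_i^2-(i+1)\sigma_{i-1}\sigma_{i+1}\big)\leq i^2\sigma_i^2\,.
\end{equation}
This proves the bound on the traceless part $S_i-H_iI$.

Put $z_{pq}=\kappa_p\kappa_q\sigma_{i-2}(\kappa|pq)$ for $p\neq q$, and $z_{pp}=0$. Applying~\eqref{eq:y} to $(\kappa|p)$ and then to $\kappa$ gives $\sum z_{pq}^2\leq i^4\sigma_i^2$. In an eigenbasis of $A$,
\[
n(n-1)\binom{n-2}i\mathcal B_i(E,E')=\sum_{p,q}(\sigma_i-y_p-y_q+z_{pq})(E_{pp}E'_{qq}-E_{pq}E'_{qp})\,.
\]
The right-hand side differs from $\sigma_i\tr E\tr E'$ by at most
\[
C\sigma_i\big(|\tr E||E'|+|E||\tr E'|+|E||E'|\big)\,.
\]
Both bounds on $\mathcal B_i$ follow, since $|E|^2=|\mathring E|^2+(\tr E)^2/n$.

For the determinant we may assume $i\geq1$. Order $\kappa_1\geq\dots\geq\kappa_n$. G\aa rding's inequality states that
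\[
\sum_p\sigma_i(\kappa|p)\,t_p\geq(i+1)\,\sigma_{i+1}(\kappa)^{\frac i{i+1}}\sigma_{i+1}(t)^{\frac1{i+1}}\qquad\text{whenever all }t_p\geq0\,.
\]
Choosing $t_p=1/\sigma_i(\kappa|p)$ for $p\leq i+1$ and $t_p=0$ otherwise gives $\prod_{p\leq i+1}\sigma_i(\kappa|p)\geq\sigma_{i+1}^{\,i}$.

Next we claim that
\begin{equation}\label{eq:LT}
\sigma_i(\kappa|p)\geq n^{-3i}\sigma_i\qquad\text{for }p>i\,.
\end{equation}
Let $s_l=\sigma_l(\kappa|1p)$. By Newton's inequality,
\[
\sigma_i(\kappa|p)^2\geq\sigma_i(\kappa|p)\sigma_i(\kappa|1)=s_i^2-s_{i-1}s_{i+1}+s_{i-1}\sigma_{i+1}\geq\frac{s_i^2}{i+1}\,.
\]
Hence $\kappa_1s_{i-1}=\sigma_i(\kappa|p)-s_i\leq n\sigma_i(\kappa|p)$. Repeating the argument for $(\kappa|1)$, and so on, we get $\kappa_1\cdots\kappa_i\leq n^i\sigma_i(\kappa|p)$. On the other hand $\kappa_{i+1}+\dots+\kappa_n>0$, so $|\kappa_q|\leq n\kappa_i$ for $q>i$. Thus $\sigma_i\leq n^{2i}\kappa_1\cdots\kappa_i$, and~\eqref{eq:LT} follows.

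By~\eqref{eq:y}, at most $4i^2$ indices $p>i+1$ have $y_p>\sigma_i/2$. For these we use~\eqref{eq:LT}. For the other indices $p>i+1$ we use $\log(1-t)\geq-t-t^2$, valid for $t\leq1/2$. Together with $\sum y_p=i\sigma_i$ and~\eqref{eq:y}, it shows that the product of $1-y_p/\sigma_i$ over these indices is at least $e^{-C}$. Altogether $\prod_p\sigma_i(\kappa|p)\geq n^{-C}\sigma_{i+1}^{\,i}\sigma_i^{\,n-i-1}$. Dividing by $\binom{n-1}i^n$ completes the proof.
\end{proof}

\noindent{\bf A Sobolev inequality.}
The next lemma rests on the tensor version of Brendle's inequality~\cite{Bre}, which is due to Wu and Yi~\cite{WY}, after Serre~\cite{Ser} and Pham~\cite{Pha}.

\begin{lem}\label{lem:sob}
For $i\leq k-1$ and $f\geq0$ of bounded variation on $\Sigma$,
\begin{equation}\label{eq:sob}
\int_\Sigma\Big(\frac1n|\tilde S_i\nabla f|+f\tilde H_{i+1}\Big)\geq n^{-C/n}\Big(\int_\Sigma f^{\frac n{n-1}}\tilde H_i\Big)^{\frac{n-1}n}.
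\end{equation}
\end{lem}

\begin{proof}
We may assume that $\Sigma$ is connected and that $f$ is smooth and positive. Let $S=f\tilde S_i$. Multiply $f$ by a constant so that the equation
\[
\Div(S\nabla\phi)=n(\det S)^{\frac1{n-1}}-|\Div S|-|S:A|
\]
has a solution $\phi$. Every $y$ in the unit ball $B^{n+1}$ equals $\nabla\phi+t\nu$ at a minimum point of $\phi-\scal xy$, for some $|t|<1$. At that point $\nabla^2\phi+tA\geq0$ and $S:(\nabla^2\phi+tA)\leq n(\det S)^{1/(n-1)}$. By the arithmetic-geometric mean inequality, the Jacobian $\det(\nabla^2\phi+tA)$ of the map $(x,t)\mapsto\nabla\phi+t\nu$ is then at most $(\det S)^{1/(n-1)}$.

Hence $|B^{n+1}|\leq2\int(\det S)^{1/(n-1)}da$. In scale-invariant form,
\[
\frac1n\int_\Sigma\big(|\Div S|+|S:A|\big)\geq(2n+2)^{-1/n}\Big(\int_\Sigma(\det S)^{\frac1{n-1}}\Big)^{\frac{n-1}n}.
\]
Finally, $\tilde H_{i+1}\geq n^{-2}\tilde H_i$ by binomial expansion. This gives $0\leq\tilde S_i:A\leq n\tilde H_{i+1}$ and, by Lemma~\ref{lem:alg}, $\det\tilde S_i\geq n^{-C}\tilde H_i^{\,n-1}$.
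\end{proof}

\noindent{\bf Transport to the sphere.}

\begin{lem}\label{lem:rays}
Let $g\geq0$ be a nonzero, continuous, compactly supported function on $\R^{n+1}$. There is a Borel unit vector field $\xi$ on $\R^{n+1}$ and, for almost every $\omega\in S^n$, there are a point $y_\omega$ and a polynomial $J_\omega(s)=\prod_{p=1}^n(s+\lambda_p)$ with $\lambda_p\geq0$, such that:
\begin{itemize}
\item $\xi(y_\omega+s\omega)=\omega$ for $s>0$;
\item $dy=|S^n|J_\omega(s)\,ds\,d\omega$ on $\{g>0\}$, where $y=y_\omega+s\omega$;
\item $\int_0^\infty g(y_\omega+s\omega)J_\omega(s)\,ds$ does not depend on $\omega$.
\end{itemize}
\end{lem}

\begin{proof}
By Kantorovich duality and Brenier's theorem~\cite{Vil}, the optimal map from $g\,dy$ to a multiple of $d\omega$ is $\xi=\nabla\phi$. Here $\phi(y)=\max_\omega(\scal y\omega-h(\omega))$, and $h$ is semiconvex on $S^n$.

Suppose that $h$ is twice differentiable at $\omega$ in the sense of Alexandrov, and that the maximum for $y$ is attained at $\omega$. Then $y=\nabla h(\omega)+t\omega$ with $\nabla^2h+tI\geq0$. For every larger $t$, the point $\omega$ is the unique maximizer. Thus, for almost every $\omega$, these values of $t$ form a half-line $[t_\omega,\infty)$. The corresponding open rays are disjoint, and the closed ones cover almost all of $\{g>0\}$.

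The map $(\omega,t)\mapsto\nabla h+t\omega$ is countably Lipschitz on the set considered, with Jacobian $\det(\nabla^2h+tI)$. Set $s=t-t_\omega$ and apply the area formula.
\end{proof}

\noindent{\bf Gaussian isoperimetry.}
Let $\Pi$ be a probability measure with density $e^{-V}$ on a convex open subset of a Euclidean space, where $D^2V\geq\varkappa I$ and $\varkappa>0$. Alternatively, let $\Pi=d\omega$ and $\varkappa=n-1$. The theorem of Bakry and Ledoux~\cite{BL} implies that
\begin{equation}\label{eq:iso}
\Per_\Pi(B)\geq c\sqrt\varkappa\;\Pi(B)\sqrt{\log(1/\Pi(B))}\qquad\text{whenever }\Pi(B)\leq\tfrac12\,.
\end{equation}

\end{document}
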